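\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\ku}{\Bbbk}
\newcommand{\toba}{\mathfrak B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathcal T}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alg}{\Aut_{\rm Alg}}
\newcommand{\Gr}{\Aut_{\rm GrAlg}}
\newcommand{\Hopf}{\Aut_{\rm Hopf}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\ad}{\operatorname{ad}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{obs}[theo]{Remark}
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Alph{problem}}

\begin{document}

\title{On algebras with few automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

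\begin{abstract}
We prove that a connected affine ind-group over an algebraically closed field either contains an additive group or is a union of tori. The theorem applies to the automorphism group of every finitely generated algebra. For commutative domains it proves the conjecture of Perepechko and Zaidenberg on rigid affine varieties, in all dimensions and all characteristics. We characterize the algebras generated in degree one whose automorphisms are all graded. In characteristic zero, we decide when the automorphism group of a connected graded algebra is algebraic, and we make these criteria explicit for all quantum nilpotent algebras. Finally, we determine the Nichols algebras of diagonal type and finite Gelfand--Kirillov dimension whose algebra automorphisms are all Hopf automorphisms.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathfrak g$ be a simple Lie algebra of rank $n\ge2$ and let $q$ be a scalar which is not a root of unity. Andruskiewitsch and Dumas \cite{AD} conjectured that $\Alg U_q^+(\mathfrak g)$ is generated by the torus $(\ku^\times)^n$ and the diagram automorphisms. As a weaker question, they asked whether it is an algebraic group. The conjecture was proved by Launois \cite{L} in type $B_2$ and by Yakimov \cite{Y} in general. Rigidity theorems have since been obtained for many other families. See \cite{GY1} for symmetric saturated quantum nilpotent algebras, \cite{JM,J} for further cases, and \cite{CPWZ} for algebras finite over their center.

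Two other problems in \cite{AD} ask how far the phenomenon extends. Here $\toba(V)$ is the Nichols algebra of a braided vector space $(V,c)$, and $\Gr$ denotes the group of automorphisms of degree zero.

\begin{problem}[{\cite[Problem 2]{AD}}]\label{pbA}
For which $(V,c)$ is every algebra automorphism of $\toba(V)$ an automorphism of braided Hopf algebras?
\end{problem}

\begin{problem}[{\cite[Problem 3]{AD}}]\label{pbB}
Which graded algebras $A$ satisfy $\Gr A=\Alg A$?
\end{problem}

Actions of the additive group $\Ga$ are an evident source of further automorphisms. It is natural to ask whether they are the only continuous source besides tori. This is a question even for commutative algebras. Perepechko and Zaidenberg \cite{PZ} conjectured that if an affine variety $X$ has no nontrivial action of $\Ga$, then the identity component of $\Aut X$ is a torus. They proved it for normal surfaces in characteristic zero. To our knowledge the conjecture was open in dimension at least three.

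The automorphism group of a finitely generated algebra is an affine ind-group in the sense of Shafarevich \cite{S,FK}. Our main result, Theorem \ref{main}, holds for all such groups and in every characteristic:

\medbreak
\begin{center}
\emph{A connected affine ind-group with no additive subgroup is a union of tori.}
\end{center}
\medbreak

The conjecture of \cite{PZ} follows, together with its noncommutative version (Corollaries \ref{alg} and \ref{pz}).

The proof occupies section one. Given a curve $\phi$ in the group, we examine $\phi(s)^{-1}\phi(t)$ as $s$ and $t$ tend to the same point at infinity. If this expression has a pole, a rescaling produces an additive subgroup. If it has none, it produces a cocharacter, and dividing by this cocharacter makes $\phi$ regular at the point. Completeness of the compactified curve then finishes the proof.

The rescaling adapts the homogenization of additive actions in \cite{DHM,CM}. For affine varieties in characteristic zero, the fact that two noncommuting tori produce an additive action is due to Flenner and Zaidenberg \cite{FZ}. Arzhantsev and Gaifullin \cite{ArG} deduced from it that a rigid variety has a unique maximal torus. The new point is to treat an arbitrary curve of automorphisms, with no torus given in advance.

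\medbreak
Section two deals with connected graded algebras. Theorem \ref{graded} answers Problem \ref{pbB} for algebras generated in degree one. Theorem \ref{few} says when $\Alg A$ is an algebraic group, and when $A$ has few automorphisms in the sense of \cite{AD}.

\medbreak
In section three we list the homogeneous locally nilpotent derivations of an arbitrary quantum nilpotent algebra in characteristic zero. No symmetry or torsion hypothesis is required. This makes the preceding criteria explicit for all quantum Schubert cell algebras and their twists.

\medbreak
Section four solves Problem \ref{pbA} for braidings of diagonal type with $\GK\toba(V)<\infty$, in characteristic zero. We do not solve it for arbitrary braidings.

\subsection*{Convention}
The field $\ku$ is algebraically closed, and $\N=\{0,1,2,\dots\}$. Varieties are reduced and of finite type, and may be reducible.

\section{Additive subgroups of ind-groups}

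In this section the characteristic of $\ku$ is arbitrary.

\subsection{Affine ind-groups}

\subsubsection{Definitions}
An \emph{affine ind-group} is a group $G$ which is the union of a chain $1\in G_1\subset G_2\subset\cdots$ of affine varieties, each closed in the next. One requires that for every $d$ the map $(g,h)\mapsto g^{-1}h$ be a morphism from $G_d\times G_d$ to some $G_e$. A morphism from a variety to $G$ is a morphism to some $G_d$. For a commutative $\ku$-algebra $S$, the set $G(S)=\bigcup_dG_d(S)$ is a group, functorially in $S$.

To describe $g\in G_d(S)$, we embed $G_d$ as a closed subset of an affine space, with $1$ at the origin, and speak of the \emph{coordinates} of $g$. For a subalgebra $S'\subset S$, we have $g\in G(S')$ exactly when the coordinates of $g$ lie in $S'$. Setting $\epsilon=0$ gives a group homomorphism
$$\lim:G(S[[\epsilon]])\to G(S).$$

The image of a homomorphism from an algebraic group to $G$ is a closed algebraic subgroup. An \emph{additive subgroup} is the image of a nontrivial homomorphism $\Ga\to G$. A \emph{cocharacter} is a homomorphism $\Gm\to G$. A \emph{curve} in $G$ is a morphism from a smooth irreducible affine curve to $G$.

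Let $G^\circ$ be the subgroup generated by the images of the curves through $1$. Every curve lies in a coset of $G^\circ$, and any two points of an irreducible variety are joined by a curve. Hence $G^\circ$ meets each $G_d$ in a union of connected components, and it is the identity component of $G$.

\subsubsection{Automorphism groups}
Let $A$ be an algebra generated by $a_1,\dots,a_m$, and let $W_d$ be the span of the words of length at most $d$. Let $G_d$ be the set of $g\in\Alg A$ with $g^{\pm1}(a_i)\in W_d$ for all $i$. The elements $g^{\pm1}(a_i)$ identify $G_d$ with a closed subset of $W_d^{2m}$. In this way $\Alg A$ is an affine ind-group.

Its cocharacters correspond to the $\Z$-gradings of $A$. Homomorphisms from $\Ga$ correspond to rational actions of $\Ga$ on $A$; in characteristic zero these are the exponentials of locally nilpotent derivations. We call $A$ \emph{rigid} if $\Alg A$ has no additive subgroup.

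\subsection{The behaviour of a curve at infinity}\label{local}

Let $G$ be an affine ind-group and let $\phi\in G(\ku((t)))$. Put
$$\Psi(s,t)=\phi(s)^{-1}\phi(t)\in G\bigl(\ku[[s,t]][(st)^{-1}]\bigr).$$
We may substitute for $s$ and $t$ any elements of the form $\epsilon^eu$, where $e\ge1$ and $u$ is a unit of $S[[\epsilon]]$. For such elements,
\begin{equation}\label{cocycle}
\Psi(a,a)=1,\qquad \Psi(a,c)=\Psi(a,b)\Psi(b,c).
\end{equation}
In particular each coordinate of $\Psi(t,tz)$ has the form
\begin{equation}\label{coord}
\sum_{n\ge -N}a_n(z)\,t^n,\qquad a_n\in\ku[z,z^{-1}],\quad a_n(1)=0.
\end{equation}
We say that $\phi$ is \emph{moderate} if no negative power of $t$ occurs in these coordinates.

\begin{lemma}\label{pole}
If $\phi$ is not moderate, there are integers $e,r\ge1$ such that $\Psi(\epsilon^e,\epsilon^e(1+\epsilon^rv))$ belongs to $G(\ku[v][[\epsilon]])$ and its limit $\gamma(v)$ is a nontrivial homomorphism $\Ga\to G$.
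\end{lemma}

\begin{proof}
For each nonzero $a_n$ in \eqref{coord}, let $c_n(z-1)^{o_n}$ be the first term of its expansion at $z=1$. Then $o_n\ge1$. The maximum of $-n/o_n$, over all $n$ and all coordinates, is attained and positive. Write it as $r/e$ with $e,r\ge1$. Thus $en+ro_n\ge0$ always, and equality occurs.

Let $S$ be a commutative algebra and let $w\in S$. Suppose that
$$a,b\in\epsilon^e(1+\epsilon S[[\epsilon]]),\qquad b/a\equiv1+\epsilon^rw \pmod{\epsilon^{r+1}}.$$
Substituting $t=a$ and $z=b/a$ in \eqref{coord}, we see that $\Psi(a,b)\in G(S[[\epsilon]])$. The coordinates of its limit are the finite sums
$$\sum_{n\,:\ en+ro_n=0}c_nw^{o_n}.$$
So this limit is $\gamma(w)$, for a morphism $\gamma:\Ga\to G$ which does not depend on $S$, $a$ or $b$. In each sum the exponents $o_n$ are distinct and positive, and some sum is nonempty. Hence $\gamma$ is not constant.

Now take $S=\ku[v,v']$ and
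$$a=\epsilon^e,\qquad b=\epsilon^e(1+\epsilon^rv),\qquad c=\epsilon^e(1+\epsilon^r(v+v')).$$
The pairs $(a,b)$, $(b,c)$ and $(a,c)$ satisfy the conditions above, with $w$ equal to $v$, $v'$ and $v+v'$ respectively. Passing to the limit in \eqref{cocycle} gives $\gamma(v+v')=\gamma(v)\gamma(v')$.
\end{proof}

If $\phi$ is moderate, we define its \emph{residue} as $\lambda(z)=\lim\Psi(\epsilon,\epsilon z)$. The identity $\Psi(\epsilon,\epsilon zz')=\Psi(\epsilon,\epsilon z)\Psi(\epsilon z,\epsilon zz')$ shows that $\lambda$ is a cocharacter.

\begin{lemma}\label{regular}
If $\phi$ is moderate and its residue is trivial, then $\phi\in G(\ku[[t]])$.
\end{lemma}

\begin{proof}
The hypothesis says that every monomial $s^it^j$ occurring in a coordinate of $\Psi(s,t)$ has $i+j>0$.

Suppose that a monomial with $i<0$ occurs. Only finitely many negative values of $i$ are possible. So the minimum of $j/(-i)$ over the monomials with $i<0$ is attained. Write it as $a/b$ with integers $a>b>0$. Then $ai+bj\ge0$ when $i<0$, and equality occurs. When $i\ge0$ we have $ai+bj\ge b(i+j)>0$.

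It follows that $\Psi(\epsilon^a,\epsilon^bz)$ belongs to $G(\ku[z,z^{-1}][[\epsilon]])$. Its limit $\Theta(z)$ is not constant, because the monomials with $ai+bj=0$ have distinct positive exponents $j$. On the other hand,
$$\Psi(\epsilon^a,\epsilon^bz)=\Psi(\epsilon^a,\epsilon^b)\,\Psi(\epsilon^b,\epsilon^bz),$$
and the last factor has limit $1$. Hence $\Theta(z)=\Theta(1)$, a contradiction.

Thus $\Psi(s,t)\in G(\ku((t))[[s]])$, and so $\phi(s)^{-1}=\Psi(s,t)\phi(t)^{-1}$ belongs to the same group. Its coordinates lie in $\ku((s))$, hence in $\ku[[s]]$. Taking inverses gives the result.
\end{proof}

\subsection{Cocharacters}

\begin{lemma}\label{commute}
Let $\lambda$ and $\mu$ be cocharacters of $G$ which do not commute. Then $G$ has an additive subgroup which is normalized, but not centralized, by $\lambda$.
\end{lemma}

\begin{proof}
The coordinates of $\lambda(t)^{-1}\mu(z)\lambda(t)$ are Laurent polynomials in $t$ and $z$, and some of them depend on $t$. Replacing $\lambda$ by its inverse if necessary, we may assume that a negative power of $t$ occurs. For $\phi(t)=\mu(t)\lambda(t)$ we have
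$$\Psi(t,tz)=\lambda(t)^{-1}\mu(z)\lambda(t)\cdot\lambda(z),$$
so $\phi$ is not moderate. Let $e,r,\gamma$ be as in Lemma \ref{pole}. The formula for $\Psi$ gives $\Psi(ct,ctz)=\lambda(c)^{-1}\Psi(t,tz)\lambda(c)$ for $c\in\ku^\times$. Put $c=u^e$, $t=\epsilon^e$ and $z=1+\epsilon^rv$, and take limits. We obtain
$$\gamma(u^{-r}v)=\lambda(u^e)^{-1}\gamma(v)\lambda(u^e),\qquad u\in\ku^\times.$$
Since $\gamma$ is not constant, its image has the required property.
\end{proof}

\begin{lemma}\label{central}
If $G$ has no additive subgroup, then every cocharacter of $G$ centralizes $G^\circ$.
\end{lemma}

\begin{proof}
Let $\mu$ be a cocharacter and let $\phi:C\to G$ be a curve with $\phi(c_0)=1$. Let $\zeta$ be a root of unity, of order $n$; then $n\ne0$ in $\ku$. Put
$$h(c)=\mu(\zeta)^{-1}\,\phi(c)\mu(\zeta)\phi(c)^{-1}.$$
By Lemma \ref{commute}, $\mu$ commutes with each of its conjugates. Therefore $h(c)^n=1$ for all $c$.

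Suppose that $h$ is not constant. We have $h(c_0)=1$, so the first nonzero term of the expansion of $h$ at $c_0$ is a nonzero tangent vector $\xi$ at $1$. Multiplication induces addition on tangent vectors at $1$. The corresponding term of $h^n$ is therefore $n\xi\ne0$, a contradiction. Thus $\phi(C)$ centralizes every $\mu(\zeta)$, and the roots of unity are dense in $\Gm$.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{main}
Let $G$ be an affine ind-group with no additive subgroup. Then $G^\circ$ is commutative and is the directed union of its closed subtori. Every curve through $1$ lies in one of these tori.
\end{theo}

\begin{proof}
The cocharacters of $G$ commute by Lemma \ref{commute}. Hence any finite number of them generate a closed subtorus, and the closed subtori form a directed family. It remains to prove the last assertion.

Let $\phi:C\to G$ be a curve through $1$, and let $\overline C$ be the smooth completion of $C$. For each of the finitely many points $p\in\overline C\setminus C$, choose a local parameter $t_p\in\ku(C)$. By Lemma \ref{pole}, the expansion of $\phi$ at $p$ is moderate. Let $\lambda_p$ be its residue.

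By Lemma \ref{central}, $\lambda_p$ commutes with $\phi$. So replacing $\phi$ by
$$\phi_p=\phi\cdot\lambda_p(t_p)^{-1}$$
replaces $\Psi(t,tz)$ by $\Psi(t,tz)\lambda_p(z)^{-1}$. Thus $\phi_p$ is moderate with trivial residue at $p$. By Lemma \ref{regular}, the rational map $\phi_p$ is regular at $p$.

Let $T$ be the torus generated by the $\lambda_p$, and let $Z$ be the closure of $\phi(C)T$. This is an affine variety, on which $T$ acts by right translation. Let $f\in\ku[Z]^T$. Then $f\circ\phi=f\circ\phi_p$ as rational functions, for every $p$. So $f\circ\phi$ is regular on $\overline C$, and is constant.

All orbits of $T$ in $Z$ have the same dimension, so all are closed. Invariant functions of a torus separate the closed orbits in an affine variety. Therefore $\phi(C)$ lies in a single orbit. This orbit contains $1$, so it is $T$.
\end{proof}

\begin{corollary}\label{alg}
Let $A$ be a finitely generated rigid algebra. Then $(\Alg A)^\circ$ is a directed union of tori. If $A$ is a domain and $\GK A<\infty$, then $(\Alg A)^\circ$ is a torus of dimension at most $\GK A$.
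\end{corollary}

\begin{proof}
Only the bound needs proof. If a torus of dimension $r$ acts faithfully on $A$, there are eigenvectors $b_1,\dots,b_r$ with linearly independent weights. In a domain, the products $b_1^{n_1}\cdots b_r^{n_r}$ are nonzero. They have distinct weights, so $\GK A\ge r$.
\end{proof}

\begin{corollary}\label{pz}
Let $X$ be an irreducible affine variety with no nontrivial action of $\Ga$. Then $(\Aut X)^\circ$ is a torus of dimension at most $\dim X$. \qed
\end{corollary}

\begin{obs}
Theorem \ref{main} applies equally to closed subgroups of $\Alg A$, such as the group of automorphisms preserving a coproduct or a Poisson bracket. It also shows that every affine ind-group with $G^\circ\ne1$ contains an additive subgroup or a nontrivial torus.
\end{obs}

\section{The case of graded algebras}

Throughout this section $A=\bigoplus_{n\ge0}A_n$ is finitely generated and $A_0=\ku$. We write $G=\Alg A$, and we denote by $\lambda$ the cocharacter defined by the grading. Thus $\Gr A$ is the centralizer of $\lambda$ in $G$.

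\subsection{Algebras whose automorphisms are graded}

\begin{theo}\label{graded}
Assume that $A$ is generated in degree one. The following are equivalent.
\begin{itemize}
\item[(i)] $\Gr A=\Alg A$.
\item[(ii)] Every additive subgroup of $G$ normalized by $\lambda$ is centralized by $\lambda$.
\end{itemize}
In characteristic zero, {\rm(ii)} means that $A$ has no nonzero locally nilpotent derivation which is homogeneous of nonzero degree.
\end{theo}

\begin{proof}
Clearly (i) implies (ii). Assume (ii) and let $g\in G$. By Lemma \ref{commute}, $g\lambda g^{-1}$ commutes with $\lambda$, so
$$A=\bigoplus_{n,j}A_n\cap g(A_j).$$
Since $g(A_0)=\ku$, we have $A_1\subset\bigoplus_{j\ge1}g(A_j)$. Taking products gives $A_n\subset\bigoplus_{j\ge n}g(A_j)$. Therefore $A_n\cap g(A_1)=0$ for $n\ne1$, and $g(A_1)\subset A_1$. This proves (i).

In characteristic zero, the additive subgroups normalized by $\lambda$ are those defined by homogeneous locally nilpotent derivations. They are centralized by $\lambda$ exactly when the degree is zero.
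\end{proof}

\subsection{Algebraicity of the automorphism group}

We say that $G$ is \emph{algebraic} if it stabilizes a finite-dimensional subspace $V$ which generates $A$. It is then a closed subgroup of $GL(V)$, acting rationally on $A$. Following \cite[Definition 2.1]{AD}, we say that $A$ has \emph{few automorphisms} if $G$ is algebraic and $G^\circ$ is a torus.

\begin{lemma}\label{bounded}
Suppose that $A$ is generated by a finite-dimensional subspace $W$ which is stable under all conjugates of $\lambda$. Then $G$ is algebraic.
\end{lemma}

\begin{proof}
Let $g\in G$. The subspace $W$ is graded for the grading $A=\bigoplus_n g(A_n)$, whose component of degree zero is $\ku$. Hence $g(A_n)$ is spanned by products of at most $n$ elements of $W$. Choose $d$ such that $A_{\le d}$ generates $A$. The span of all the spaces $g(A_{\le d})$ is then finite-dimensional and stable under $G$.
\end{proof}

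\begin{theo}\label{few}
{\rm(i)} The algebra $A$ has few automorphisms if and only if it is rigid.

{\rm(ii)} In characteristic zero, $G$ is algebraic if and only if the degrees of the nonzero homogeneous locally nilpotent derivations of $A$ are bounded above.
\end{theo}

\begin{proof}
(i) A torus has no additive subgroup. Conversely, let $A$ be rigid. By Lemma \ref{commute}, every conjugate of $\lambda$ commutes with $\lambda$, and so stabilizes each $A_{\le d}$. Thus $G$ is algebraic by Lemma \ref{bounded}, and $G^\circ$ is a torus by Theorem \ref{main}.

(ii) If $G$ stabilizes a finite-dimensional generating subspace, so does every locally nilpotent derivation. This bounds their degrees.

Conversely, let $m\ge0$ be a bound. Let $E$ be the derivation acting on $A_n$ by $n$, and let $E'=gEg^{-1}$ with $g\in G$. Suppose that the highest homogeneous component $\partial$ of $E'$ has degree $j>0$. For $a\in A_n$, the element $\partial^r(a)$ is the component of degree $n+rj$ of $E'^r(a)$. It vanishes for large $r$, because $E'$ is locally finite. So $\partial$ is locally nilpotent, and $j\le m$.

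It follows that the conjugates of $E$ span a finite-dimensional space $\mathfrak e$ of derivations. This space is stable under $G$, hence under each $\ad E'$, so it is a Lie algebra. It has a basis $E_1,\dots,E_s$ of conjugates of $E$. By the Poincar\'e--Birkhoff--Witt theorem, the $\mathfrak e$-module generated by $a\in A$ is $\ku[E_1]\cdots\ku[E_s]a$, which is finite-dimensional. Now apply Lemma \ref{bounded} to the $\mathfrak e$-module generated by a finite set of generators of $A$.
\end{proof}

\section{The case of quantum nilpotent algebras}\label{qna}

From now on $\ku$ has characteristic zero.

\subsection{Prime elements and the quantum torus}

\subsubsection{Definition}
A \emph{quantum nilpotent algebra} is an iterated Ore extension
$$R=\ku[X_1][X_2;\sigma_2,\delta_2]\cdots[X_N;\sigma_N,\delta_N]$$
with a rational action of a torus $H$, subject to three conditions. The $X_k$ are eigenvectors of $H$. The $\delta_k$ are locally nilpotent. For each $k\geq1$, some element of $H$ acts as $\sigma_k$ on $X_1,\dots,X_{k-1}$ and has an eigenvalue on $X_k$ which is not a root of unity.

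Such an algebra is a noetherian domain of Gelfand--Kirillov dimension $N$. Examples are the quantum Schubert cell algebras $U_q^+[w]$, for $q$ not a root of unity. The class is closed under tensor products, and under twists by bicharacters of the weight lattice.

\subsubsection{Known structure}\label{known}
We use the following results of \cite{LLR} and \cite[Sections 2--4]{GY2}. There are eigenvectors $y_1,\dots,y_N\in R$, commuting up to scalars, whose Laurent monomials $y^m$, $m\in\Z^N$, form a basis of a quantum torus $\T$ with $R\subset\T\subset\operatorname{Frac}R$. Some of the $y_k$, denoted by $p_1,\dots,p_n$, are normal in $R$ and generate completely prime ideals. Moreover:
\begin{itemize}
\item[(a)] every nonzero $H$-stable prime ideal of $R$ contains some $p_i$;
\item[(b)] every normal eigenvector of $R$ is a scalar multiple of a monomial in the $p_i$;
\item[(c)] for each $k$, either $y_k=X_k$, or $y_k=y_jX_k-c_k$, where $j<k$, the element $y_j$ is not one of the $p_i$, and $c_k\in\ku\langle X_1,\dots,X_{k-1}\rangle$.
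\end{itemize}
Let $\T^+$ be the span of the Laurent monomials in which all the $p_i$ have nonnegative exponents. By (c) and induction on $k$, we have $R\subset\T^+$.

\begin{lemma}\label{primes}
{\rm(i)} $R\cap p_i\T^+=p_iR$ for all $i$.

{\rm(ii)} A central monomial of $\T$ is a Laurent monomial in the $p_i$, up to a scalar. Distinct central monomials have distinct weights.
\end{lemma}

\begin{proof}
(i) Let $a\in R\cap p_i\T^+$. There is a monomial $b\in R$ in the $y_k$ other than $p_1,\dots,p_n$ such that $ab\in p_iR$. Since $b\notin p_i\T^+$ and $p_iR$ is completely prime, we get $a\in p_iR$.

(ii) Let $z$ be a central eigenvector of $\T$. The ideal $\{a\in R:za\in R\}$ is nonzero and $H$-stable. It contains a product of its minimal primes, which are $H$-stable. By (a) it contains a monomial $f$ in the $p_i$. Then $zf$ is a normal eigenvector of $R$. By (b), $z$ is a scalar multiple of a Laurent monomial in the $p_i$. The sum of two distinct central monomials of the same weight would contradict this.
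\end{proof}

\subsection{Locally nilpotent derivations}

For an additive map $v:\Z^N\to\ku$, let $\theta_v$ be the derivation $y^m\mapsto v(m)y^m$ of $\T$. We write $\theta_i$ for $\theta_v$ when $v(m)$ is the exponent of $p_i$ in $y^m$.

\begin{defi}
The prime $p_i$ is \emph{detached} if $\theta_i(R)\subset R$. A \emph{root} of $R$ is a derivation $fp_i^{-1}\theta_i$, where $p_i$ is detached, $f$ is a monomial in the $p_j$ with $j\ne i$, and $fp_i^{-1}$ is central. We allow $f=1$.
\end{defi}

If $p_i$ is detached, then $R$ is the sum of its eigenspaces for $\theta_i$. Lemma \ref{primes}(i) then gives
\begin{equation}\label{detached}
R=\bigoplus_{r\ge0}R'p_i^r,\qquad R'=R\cap\ker\theta_i .
\end{equation}
Thus $R$ is a skew polynomial ring $R'[p_i;\sigma]$, and a root is a derivation which kills $R'$ and sends $p_i$ to $f$.

\begin{theo}\label{roots}
Up to scalars, the nonzero locally nilpotent derivations of $R$ which are eigenvectors of $H$ are exactly the roots of $R$.
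\end{theo}

\begin{proof}
By \eqref{detached}, a root preserves $R$ and lowers the degree in $p_i$. So it is locally nilpotent.

Conversely, let $\partial$ be a derivation as in the statement. It extends to $\T$, where it is a finite sum $\sum_m\partial_m$ of nonzero derivations, with $\partial_m$ homogeneous of degree $m\in\Z^N$. If $y^m$ is not central, then $\partial_m$ is a scalar multiple of $\ad y^m$. If $y^m$ is central, then $\partial_m=y^m\theta_v$ for some $v$. This is the description of the derivations of a quantum torus in \cite{OP}.

\medbreak
\emph{Step 1: there is only one term, and its monomial is central.}

All the $y^m$ which occur have the weight of $\partial$. By Lemma \ref{primes}(ii), at most one of them is central. If the claim fails, the convex hull of the exponents therefore has a vertex $m$ with $y^m$ not central. Choose $k$ with $y_ky^m=\eta y^my_k$ and $\eta\ne1$, and write $\partial_m=c\ad y^m$. Let $\mathbf e_k$ be the exponent of $y_k$. Since $m$ is a vertex, the component of $\partial^r(y_k)$ in degree $\mathbf e_k+rm$ is
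$$\partial_m^r(y_k)=c^r(1-\eta)^r(y^m)^ry_k.$$
This is nonzero for every $r$, contrary to local nilpotence.

\medbreak
\emph{Step 2: $\partial$ has the form $fp_i^{-1}\theta_i$.}

Write $\partial=z\theta_v$ with $z=y^m$ central. Then
$$\partial^r(y_k)=\prod_{j=0}^{r-1}\bigl(v(\mathbf e_k)+jv(m)\bigr)\,z^ry_k.$$
So $v(\mathbf e_k)\in-\N\,v(m)$ for all $k$. As $v\ne0$, we can rescale $\partial$ so that $v(m)=-1$, and then $v(\mathbf e_k)\in\N$ for all $k$. It follows that some exponent of $z$ is negative. By Lemma \ref{primes}(ii), it is the exponent of a prime $p_i$.

Let $k$ be any index with $v(\mathbf e_k)\ne0$. Then $zy_k\in R\subset\T^+$. This forces $y_k=p_i$. It also forces the exponent of $p_i$ in $z$ to be $-1$, and the other exponents to be nonnegative. Consequently $\theta_v=\theta_i$ and, up to a scalar, $z=fp_i^{-1}$ with $f$ a monomial in the other primes.

\medbreak
\emph{Step 3: $p_i$ is detached.}

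For $a\in R$ we have $\theta_i(a)\in\T^+$ and $f\theta_i(a)=p_i\partial(a)\in R$. Lemma \ref{primes}(i) lets us cancel the prime factors of $f$ one at a time. Hence $\theta_i(a)\in R$.
\end{proof}

Derivations of uniparameter quantum nilpotent algebras were described in \cite{LLO}, also by passing to a quantum torus.

\begin{corollary}\label{qnacor}
The group $(\Alg R)^\circ$ is a torus if and only if $R$ has no root. Suppose further that $R$ is graded by a cocharacter of $H$ for which all the $X_k$ have positive degree. Then:
\begin{itemize}
\item[(i)] $R$ has few automorphisms if and only if it has no root;
\item[(ii)] $\Alg R$ is algebraic if and only if $R$ has finitely many roots;
\item[(iii)] if $R$ is generated in degree one, then $\Gr R=\Alg R$ if and only if all roots have degree zero.
\end{itemize}
\end{corollary}

\begin{proof}
Choose a total order on the character group of $H$, compatible with addition. The highest component of a nonzero locally nilpotent derivation is again locally nilpotent, so it is a multiple of a root. If the derivation is homogeneous for the given grading, this root has the same degree. In the graded case the $p_j$ have positive degree, so there are finitely many roots of degree at most a given bound. Now apply Corollary \ref{alg} and Theorems \ref{few} and \ref{graded}.
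\end{proof}

The grading by height satisfies the hypothesis for every $U_q^+[w]$ and all its twists.

\section{The case of Nichols algebras of diagonal type}

\subsection{Notations}
Let $V$ have a basis $(x_i)_{i\in I}$ with $c(x_i\otimes x_j)=q_{ij}x_j\otimes x_i$. The algebra $\toba(V)$ is graded by $\Z^I$, with $x_i$ in degree $\alpha_i$. Let $H$ be the corresponding diagonal torus of $GL(V)$, and let $\chi$ be the bicharacter with $\chi(\alpha_i,\alpha_j)=q_{ij}$. The Dynkin diagram of $V$ joins distinct vertices $i,j$ when $q_{ij}q_{ji}\ne1$. By \cite[Theorem 1.4]{AD}, $\Hopf\toba(V)$ is the group $GL(V,c)$ of linear automorphisms of $V$ which preserve $c$.

\subsection{Roots of unity}

\begin{lemma}\label{torsion}
Suppose that some $q_{ii}$ is a root of unity different from $1$. Then $\Gr\toba(V)\ne\Alg\toba(V)$, unless $\dim V=1$ and $q_{ii}=-1$.
\end{lemma}

\begin{proof}
Let $\ell$ be the order of $q_{ii}$, so that $x_i^\ell=0$ and $x_i^{\ell-1}\ne0$. If $x_i$ is not central, then $\ad x_i$ is a nonzero nilpotent derivation of degree one. If $x_i$ is central, consider the derivation $x_iE$, where $E$ multiplies a homogeneous element by its total degree. Its $r$-th power takes values in $x_i^r\toba(V)$, so it is nilpotent. It is nonzero outside the stated case, since $x_ix_j\ne0$ for $j\ne i$, and $x_i^2\ne0$ for $\ell>2$. Apply Theorem \ref{graded}.
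\end{proof}

In the exceptional case $\toba(V)=\ku[x]/(x^2)$, and all three automorphism groups equal $\ku^\times$.

\subsection{The remaining braidings}\label{cartan}
Assume that $\GK\toba(V)<\infty$ and that no $q_{ii}$ is a root of unity different from $1$. The root system of $V$ is finite by \cite{AG}. By \cite{H}, there is then a Cartan matrix $(a_{ij})$ of finite type with $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$. A vertex with $q_{ii}=1$ is isolated, and we take $a_{ij}=0$ for such a vertex and all $j\neq i$.

It follows that $\toba(V)$ is a bicharacter twist of a tensor product with one factor for each connected component of the diagram. The factor is $\ku[x_i]$ for an isolated vertex, and otherwise $U_q^+(\mathfrak g)$ with $q$ not a root of unity. See \cite{AS,HS}. In particular $\toba(V)$ is a quantum nilpotent algebra for the torus $H$, and it is defined by the quantum Serre relations.

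For $i\ne j$, put
$$\Lambda_{ij}=\{q_{ij}q_{ii}^r:0\le r\le-a_{ij}\}.$$
If $L_i$ and $R_i$ denote left and right multiplication by $x_i$, the Serre relations are
\begin{equation}\label{serre}
\prod_{\xi\in\Lambda_{ij}}(L_i-\xi R_i)\,x_j=0.
\end{equation}

Let $\varpi_l$ be the fundamental weights, let $w_0$ be the longest element of the Weyl group, and put $\beta_l=\varpi_l-w_0\varpi_l$. The primes of \ref{known} are elements $p_l$, $l\in I$, of degree $\beta_l$. In an untwisted factor they are the quantum minors, and they can be labelled so that
$$p_lx_j=q^{-(\varpi_l+w_0\varpi_l,\alpha_j)}x_jp_l,$$
where $q_{jj}=q^{(\alpha_j,\alpha_j)}$; see \cite{C,GY3}. The twist multiplies this scalar by $\chi(\beta_l,\alpha_j)q^{-(\beta_l,\alpha_j)}$ when $l$ and $j$ are in the same component. For different components the scalar is $\chi(\beta_l,\alpha_j)$. In all cases,
\begin{equation}\label{tlj}
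p_lx_j=t_{lj}\,x_jp_l,\qquad t_{lj}=q_{jj}^{-\delta_{lj}}\chi(\beta_l,\alpha_j).
\end{equation}
If $l$ is isolated then $p_l=x_l$. Otherwise $p_l$ has total degree at least two.

\begin{theo}\label{nichols}
Let $(V,c)$ be of diagonal type, with $\GK\toba(V)<\infty$. Then
$$\Hopf\toba(V)=\Gr\toba(V)=\Alg\toba(V)$$
if and only if either $\dim V=1$ and $c=-\operatorname{id}$, or the following three conditions hold.
\begin{itemize}
\item[(i)] No $q_{ii}$ is a root of unity different from $1$.
\item[(ii)] If $i$ is isolated and $m\in\N^{I\setminus\{i\}}$ satisfies
$$t_{ij}=\prod_{l\ne i}t_{lj}^{m_l}\quad\text{for all }j\in I,$$
then $m$ is the unit vector at an isolated vertex $l$, and $q_{ii}=q_{ll}=1$.
\item[(iii)] Every permutation $\sigma$ of $I$ with $\Lambda_{\sigma(i)\sigma(j)}=\Lambda_{ij}$ for all $i\ne j$ preserves the matrix $(q_{ij})$.
\end{itemize}
\end{theo}

\begin{proof}
By Lemma \ref{torsion} we may assume (i), so that \ref{cartan} applies.

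\medbreak
\emph{Step 1: the roots.}

By \eqref{detached}, a detached prime does not lie in the square of the augmentation ideal. So it has degree one, and it is $x_i$ for an isolated vertex $i$. Conversely, such an $x_i$ generates a twisted tensor factor, so it is detached. By \eqref{tlj}, the roots of $\toba(V)$ correspond to the solutions $(i,m)$ of the equations in (ii), with $f=\prod_lp_l^{m_l}$.

A root has degree zero exactly when $f=x_l$ for an isolated vertex $l\neq i$. In that case the equations say that $q_{il}=q_{li}=1$, and that $q_{ij}=q_{lj}$ and $q_{ji}=q_{jl}$ for $j\ne i,l$. The corresponding automorphisms are the transvections $x_i\mapsto x_i+ux_l$. For $u\ne0$, they preserve $c$ exactly when the rows $i,l$ of the braiding matrix agree and the columns $i,l$ agree. This means that $q_{ii}=q_{ll}=1$.

By Corollary \ref{qnacor}(iii), condition (ii) therefore says that $\Gr\toba(V)=\Alg\toba(V)$ and that the exponentials of all roots preserve $c$.

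\medbreak
\emph{Step 2: the graded automorphisms.}

The group $\Gamma=\Gr\toba(V)$ is a closed subgroup of $GL(V)$ containing $H$. Its Lie algebra is spanned by that of $H$ and by some elementary matrices. These act as locally nilpotent derivations, so they are roots by Theorem \ref{roots}. Since maximal tori are conjugate, $\Gamma$ is generated by $H$, by the exponentials of the roots of degree zero, and by the permutation matrices which it contains.

The relations of $\toba(V)$ in the degrees $\N\alpha_i+\alpha_j$ are the multiples of \eqref{serre} by polynomials in $L_i$ and $R_i$. Hence a permutation belongs to $\Gamma$ exactly when it preserves all the sets $\Lambda_{ij}$. It belongs to $GL(V,c)$ exactly when it preserves $(q_{ij})$. Together with Step 1, this proves the theorem.
\end{proof}

\begin{corollary}
Suppose that the Dynkin diagram of $V$ is connected, that $\dim V\ge2$, and that $\GK\toba(V)<\infty$. Then $\Alg\toba(V)=\Hopf\toba(V)$ if and only if no $q_{ii}$ is a root of unity. In that case
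$$\Alg\toba(V)\simeq(\ku^\times)^I\rtimes\{\sigma\in\mathbb S_I: q_{\sigma(i)\sigma(j)}=q_{ij}\text{ for all }i,j\}.$$
\end{corollary}

\begin{proof}
There is no isolated vertex. So, by \ref{cartan}, condition (i) of the theorem holds exactly when no $q_{ii}$ is a root of unity. Assume that it holds. Condition (ii) is then empty, and there are no roots.

A permutation preserving the sets $\Lambda_{ij}$ preserves their sizes $1-a_{ij}$. It is thus an automorphism of the Cartan matrix, and so it preserves the $q_{ii}$. Since $q_{ii}$ has infinite order, $q_{ii}$ and $\Lambda_{ij}$ determine the first term $q_{ij}$ of the progression. This proves (iii). The description of the group follows from Step 2 above.
\end{proof}

For the Drinfeld--Jimbo braiding, the corollary recovers the theorem of \cite{Y} in characteristic zero. Here arbitrary twists are allowed, including twists by roots of unity.

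\end{document}
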